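\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Rb}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}
\newcommand{\ltwo}[1]{\norm{#1}_{L^2}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\title[Schr\"odinger observability via Jensen's inequality]{Observability of Schr\"odinger equations in Euclidean space via Jensen's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a short proof of the theorem of Green and Kleinhenz that a uniformly continuous function satisfying the comb geometric control condition observes the Schr\"odinger equation on $\Rb^d$. The proof shows that relative density alone is sufficient, in every dimension and in arbitrary time $T$, with cost $Ce^{C/T}$. This answers one of their questions. The same estimate gives their theorem on the fractional Schr\"odinger equation, with a smaller cost. The only tools are Plancherel's theorem and Jensen's inequality for bounded holomorphic functions on a half-plane.
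\end{abstract}
\maketitle

\section{Introduction}
Let $u$ solve the free Schr\"odinger equation on $\Rb^d$,
\begin{equation}\label{e:schro}
iu_t-\Delta u=0,\qquad u(0)=u_0\in L^2(\Rb^d).
\end{equation}
A function $a:\Rb^d\to[0,1]$ observes this equation in time $T$, at cost $C$, if every solution satisfies
\begin{equation}\label{e:ob}
\ltwo{u_0}^2\le C\int_0^T\int_{\Rb^d}a(x)|u(t,x)|^2\,dx\,dt.
\end{equation}
We would like to decide this from the geometry of $a$. Two conditions are classical. The function $a$ satisfies the \emph{geometric control condition} (GCC) if, for some $L,\gamma>0$, its average over each line segment of length at least $L$ is at least $\gamma$. It is \emph{relatively dense} if, for some $L,\gamma>0$, its average over each axis-parallel cube of side $L$ is at least $\gamma$. For uniformly continuous $a$, the first condition is known to be sufficient for \eqref{e:ob} and the second to be necessary. When $d\ge2$ they are far apart.

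Green and Kleinhenz \cite{GK26} recently proved two theorems in this setting, and our purpose is to derive both from one elementary estimate. Their first theorem concerns the fractional propagators
\[
S_\beta(t)=\exp\big(-it(-\Delta)^{\frac{\beta+1}{2}}\big),\qquad 0\le\beta\le1.
\]

\begin{theorem}\label{thm:gcc}
Suppose $a:\Rb^d\to[0,1]$ is uniformly continuous.
\begin{itemize}
\item[(i)] For $\beta\in[0,1)$, the GCC holds if and only if there are $C,T>0$ such that
\begin{equation}\label{e:frac-ob}
\ltwo{u_0}^2\le C\int_0^T\int_{\Rb^d}a\,|S_\beta(t)u_0|^2\,dx\,dt\qquad\text{for all }u_0\in L^2(\Rb^d).
\end{equation}
\item[(ii)] For $\beta\in(0,1]$, the GCC implies \eqref{e:frac-ob} for every $T>0$, at cost $C\exp(CT^{-1/\beta})$ with $C$ independent of $T$.
\end{itemize}
\end{theorem}

This is \cite[Theorem 1]{GK26}, where the cost in (ii) is $C\exp(CT^{-2/\beta})$.

Their main theorem treats the endpoint $\beta=1$, where the GCC is no longer necessary. It uses a weaker condition, the \emph{comb GCC}, which asks for control along sufficiently many parallel lines in each of a sufficiently fine set of directions. We recall the definition in Section \ref{s:comb}.

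\begin{theorem}[{\cite[Theorem 2]{GK26}}]\label{thm:comb}
Let $d\ge1$, and let $a:\Rb^d\to[0,1]$ be a uniformly continuous function with the comb GCC. Then, for some $C,T>0$, all solutions of \eqref{e:schro} satisfy
\[
\ltwo{u_0}^2\le C\int_0^T\int_{\Rb^d}|a(x)u(t,x)|^2\,dx\,dt.
\]
\end{theorem}

The proof in \cite{GK26} is an induction on the dimension. It constructs smooth minorants of $a$ with bounded transfer functions, runs a commutator argument in each frequency sector, and joins the sectors by almost orthogonality. Low frequencies are handled by the Logvinenko--Sereda theorem, and Miller's criterion \cite{Mil05} converts the resulting resolvent estimate into observability.

We use none of these steps. Fubini's theorem shows that the comb GCC implies relative density, and we prove directly that relative density is enough.

\begin{theorem}\label{thm:dense}
Let $d\ge1$, and let $a:\Rb^d\to[0,1]$ be uniformly continuous. The following are equivalent.
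\begin{itemize}
\item[(i)] $a$ is relatively dense.
\item[(ii)] The inequality \eqref{e:ob} holds for some $C,T>0$.
\item[(iii)] There is $C>0$ such that, for every $T>0$, \eqref{e:ob} holds at cost $Ce^{C/T}$.
\end{itemize}
\end{theorem}

Thus \cite[Question 1]{GK26} has an affirmative answer, and $T$ can be chosen freely in Theorem \ref{thm:comb}. For example, any union of balls of a fixed radius, one placed arbitrarily in each cell of the unit lattice, is an observation set.

The idea is the following. Take the windowed Fourier transform of the solution at frequency $\xi$, and follow it along a line $x+tv$. If $v$ is the slope of a plane lying below the graph of the symbol, then after a modulation we obtain a function of $t$ that is bounded and holomorphic in a half-plane. By Jensen's inequality, its value at an imaginary time is small whenever it is small on a set of real times of definite measure. Passing to imaginary time damps the frequencies far from $\xi$, but this loss disappears when we integrate over $\xi$. With one velocity for each $\xi$, this argument needs the GCC. For the paraboloid we can use $d+1$ velocities at once. Together they sweep out an open region of space-time, and relative density suffices.

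Our constants depend on the modulus of continuity of $a$, so the argument leaves the following open.

\begin{question}
For $d\ge2$, does Theorem \ref{thm:dense} hold for all measurable $a:\Rb^d\to[0,1]$?
\end{question}

\subsection{Literature Review}
The necessity of relative density is due to Martin and Pravda-Starov \cite{MPS21} and to Huang, Wang and Wang \cite{HWW22}. Both papers also prove sufficiency when $d=1$, and Su, Sun and Yuan \cite{SSY25} obtained arbitrary time in that case. These one-dimensional results allow measurable sets.

For $d\ge2$, sufficiency was known under the GCC \cite{BJ16,Tau23} and for periodic open sets \cite{Wun17,Tau23}, the latter by reduction to the torus \cite{Jaf90,Kom92}. It is also known for periodic measurable sets in the plane \cite{LBM23}, and for sets that are sufficiently dense at scales shrinking at infinity \cite{LBY26a}. The closest work to ours is \cite{GK26}. To our knowledge, the sufficiency in Theorem \ref{thm:dense} is new for $d\ge2$.

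The ingredients of the proof have earlier sources. Applying Jensen's inequality with the Poisson kernel and then integrating over translations is the classical complex-analytic proof of the Logvinenko--Sereda theorem; see \cite{LS74,HJ94}. Lemma \ref{l:jensen} is a form of the two-constants inequality used there. Green, Jaye and Mitkovski \cite{GJM22} localize in frequency with modulations of a compactly supported window, at the price of thickening the observation set. We use the continuous version of this device, the short-time Fourier transform \cite{Gro01}.

Holomorphic extension in time gives unique continuation for Schr\"odinger waves in the work of Burq and Zhu \cite{BZ25a,BZ25b}, and a passage from the Schr\"odinger equation to the heat equation is central to \cite{SSY25}. Our moving frames are Galilean transformations when $\beta=1$; these are used on the torus in \cite{BZ25a,LBY26b}. The necessity arguments are standard wave packet tests. What we add is to apply Jensen's inequality in several moving frames simultaneously, and then to average over all of phase space.

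\subsection{Paper Outline}
Section \ref{s:criterion} states the main estimate, Proposition \ref{p:main}. Section \ref{s:fractional} deduces Theorem \ref{thm:gcc} from it, and Section \ref{s:endpoint} deduces Theorems \ref{thm:dense} and \ref{thm:comb}. The proposition is proved in Section \ref{s:proof}. A reader interested only in Theorem \ref{thm:comb} can skip Section \ref{s:fractional}.

\section{The main estimate}\label{s:criterion}
We use the unitary Fourier transform $\hat f(\xi)=(2\pi)^{-d/2}\int e^{-ix\cdot\xi}f(x)\,dx$, and write $E_r=\{x:\dist(x,E)<r\}$. Let $\mu$ be the probability measure
\[
d\mu(s)=\prod_{j=1}^n\frac{ds_j}{\pi(1+s_j^2)},\qquad s\in\Rb^n.
\]
We will need only $n=1$ and $n=d+1$.

\begin{proposition}\label{p:main}
Let $p:\Rb^d\to\Rb$ be continuous, $E\subset\Rb^d$ a Borel set, $T,K,r>0$, and $\alpha\in(0,1]$. Given Borel functions $c_j:\Rb^d\to\Rb$ and $v_j:\Rb^d\to\Rb^d$ for $1\le j\le n$, put
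\begin{equation}\label{e:q}
q_j(\xi,\eta)=T\big[p(\xi+\eta)-c_j(\xi)-v_j(\xi)\cdot\eta\big].
\end{equation}
Assume that
\begin{itemize}
\item[(a)] $q_j\ge0$ everywhere, and $\sum_jq_j(\xi,\eta)\le K$ for all $\xi\in\Rb^d$ and $|\eta|\le1$;
\item[(b)] for all $x,\xi\in\Rb^d$ we have $\mu(\Omega_{x,\xi})\ge\alpha$, where
\[
\Omega_{x,\xi}=\Big\{s\in\Rb^n:\ 0\le\sum_js_j\le1,\quad x+T\sum_js_jv_j(\xi)\in E\Big\}.
\]
\end{itemize}
Then, with $A$ depending only on $d$ and $r$, every $u_0\in L^2(\Rb^d)$ satisfies
\[
\ltwo{u_0}^2\le\frac{(Ae^{2K})^{1/\alpha}}{T}\int_0^T\int_{E_r}|e^{-itp(D)}u_0|^2\,dx\,dt.
\]
\end{proposition}

Condition (a) says that $n$ planes lie below the graph of $p$ and are close to it near $\xi$. Condition (b) says that travelling with their slopes as velocities, for independent random times, has a definite chance of ending in $[0,T]\times E$. The proof is in Section \ref{s:proof}.

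In both applications $E$ is a level set. Given a uniformly continuous $a:\Rb^d\to[0,1]$ and $\gamma>0$, let $E=\{a\ge\gamma/2\}$ and choose $r>0$ so that $a\ge\gamma/4$ on $E_r$. Then
\begin{equation}\label{e:level}
a\le\frac\gamma2+\one_E,\qquad \one_{E_r}\le\frac4\gamma\,a.
\end{equation}
By the first inequality, $E$ occupies a proportion at least $\gamma/2$ of any segment or cube on which $a$ has average at least $\gamma$. By the second, an estimate from $E_r$ gives an estimate from $a$.

\section{Fractional case}\label{s:fractional}
In this section $p(\xi)=|\xi|^{1+\beta}$ with $\beta\in[0,1]$, so that $S_\beta(t)=e^{-itp(D)}$. For $\xi\ne0$, set
\[
b(\xi,\eta)=p(\xi+\eta)-p(\xi)-\nabla p(\xi)\cdot\eta.
\]
Since $p$ is convex, $b\ge0$. Taylor's theorem gives
\begin{equation}\label{e:taylor}
b(\xi,\eta)\le C|\xi|^{\beta-1}|\eta|^2\qquad\text{for }|\eta|\le|\xi|/2.
\end{equation}

\subsection{Proof of Sufficiency in Theorem \ref{thm:gcc}}
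Let $a$ satisfy the GCC with constants $L,\gamma$, and take $E,r$ as in \eqref{e:level}. Suppose that $T>0$ and $R\ge2$ satisfy $TR^\beta\ge L$. Put $\xi^*=\xi$ if $|\xi|\ge R$, and $\xi^*=(R,0,\dots,0)$ otherwise. We apply Proposition \ref{p:main} with $n=1$ and the tangent plane at $\xi^*$:
\[
v_1(\xi)=\nabla p(\xi^*),\qquad c_1(\xi)=p(\xi^*)+v_1(\xi)\cdot(\xi-\xi^*).
\]
Then $q_1(\xi,\eta)=Tb(\xi^*,\xi-\xi^*+\eta)\ge0$. Let $|\eta|\le1$. If $|\xi|\ge R$, then $q_1\le CT$ by \eqref{e:taylor}. If $|\xi|<R$, then each term of $b$ is $O(R^{1+\beta})$. So (a) holds with $K=CTR^{1+\beta}$.

The segment $\{x+sTv_1(\xi):0\le s\le1\}$ has length at least $TR^\beta\ge L$, so $\Omega_{x,\xi}$ has Lebesgue measure at least $\gamma/2$. The density of $\mu$ is at least $1/(2\pi)$ on $[0,1]$, and (b) holds with $\alpha=\gamma/(4\pi)$.

We conclude that \eqref{e:frac-ob} holds at cost $CT^{-1}\exp(CTR^{1+\beta})$. For $\beta=0$, choose $T=L$ and $R=2$. For $\beta>0$ and $T\le1$, choose $R=\max\{2,(L/T)^{1/\beta}\}$; the cost is then at most $C\exp(CT^{-1/\beta})$. The estimate for $T=1$ implies the one for $T>1$. \qed

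\subsection{Proof of Necessity in Theorem \ref{thm:gcc}}
Let $\beta<1$, assume \eqref{e:frac-ob} with constants $C_0$ and $T$, and put $\delta=1/(8C_0T)$. Choose $r>0$ so that $|a(x)-a(y)|\le\delta$ for $|x-y|\le r$, and fix $\varphi\in C_c^\infty(B(0,r))$ with $\ltwo{\varphi}=1$. For $x_0\in\Rb^d$ and $\xi\neq0$, consider the packet
\[
U(t,x)=e^{i(x\cdot\xi-tp(\xi))}\varphi\big(x-x_0-t\nabla p(\xi)\big).
\]
For $0\le t\le T$, Plancherel's theorem and \eqref{e:taylor} give
\begin{align*}
\ltwo{S_\beta(t)U(0)-U(t)}^2&=\int|e^{-itb(\xi,\eta)}-1|^2|\hat\varphi(\eta)|^2\,d\eta\\
&\le CT^2|\xi|^{2\beta-2}\int|\eta|^4|\hat\varphi|^2\,d\eta+4\int_{|\eta|>|\xi|/2}|\hat\varphi|^2\,d\eta.
\end{align*}
Since $\beta<1$, we can fix $R$ so large that this is at most $\delta$ whenever $|\xi|=R$. Applying \eqref{e:frac-ob} to $U(0)$, we get
\[
1\le2C_0\int_0^T\int a|U|^2\,dx\,dt+2C_0T\delta\le2C_0\int_0^Ta\big(x_0+t\nabla p(\xi)\big)\,dt+\frac12.
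\]
The point $x_0$ and the direction of $\xi$ are arbitrary. Hence $a$ has average at least $2\delta$ on every segment of length $L=(1+\beta)R^\beta T$. At least half of any longer segment can be filled by nonoverlapping segments of length $L$, so the GCC holds with $\gamma=\delta$. \qed

\section{The endpoint case: Schr\"odinger observability}\label{s:endpoint}
Now let $p(\xi)=|\xi|^2$. If $u$ solves \eqref{e:schro}, then $\overline{u(t)}=e^{-itp(D)}\overline{u_0}$. It is therefore equivalent to prove \eqref{e:ob} for $e^{-itp(D)}$.

\subsection{Relative density}
\begin{proof}[Proof of Theorem \ref{thm:dense}]
We begin with (i)$\Rightarrow$(iii). Let $a$ be relatively dense with constants $L,\gamma$, and take $E,r$ as in \eqref{e:level}. We may assume $T\le1$. Let $e_1,\dots,e_d$ be the standard basis, and set
\[
w_j=\frac{L}{2T}\,e_j\quad(1\le j\le d),\qquad w_{d+1}=0.
\]
We apply Proposition \ref{p:main} with $n=d+1$ and the tangent planes at the points $\xi+w_j$:
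\[
v_j(\xi)=2(\xi+w_j),\qquad c_j(\xi)=|\xi|^2-|w_j|^2.
\]
Then
\[
q_j(\xi,\eta)=T|\eta-w_j|^2,
\]
which does not depend on $\xi$. So (a) holds with $K=(d+1)\big(2T+\frac{L^2}{2T}\big)$.

To check (b), use the coordinates $s'=(s_1,\dots,s_d)$ and $\sigma=s_1+\dots+s_{d+1}$ on $\Rb^{d+1}$. This change of variables preserves Lebesgue measure, and
\[
x+T\sum_js_jv_j(\xi)=x+2T\sigma\xi+Ls'.
\]
For fixed $\sigma$, this point runs over a cube of side $L$ as $s'$ runs over $[0,1]^d$. Hence the part of $\Omega_{x,\xi}$ on which $(s',\sigma)\in[0,1]^{d+1}$ has Lebesgue measure at least $\gamma/2$. On that part $|s_j|\le d$ for every $j$, so (b) holds with
\[
\alpha=\frac\gamma2\,\big(\pi(1+d^2)\big)^{-(d+1)}.
\]
Since $\alpha$ is independent of $T$ and $K\le C/T$, Proposition \ref{p:main} and \eqref{e:level} give (iii).

The implication (iii)$\Rightarrow$(ii) is trivial. For completeness we recall the known proof of (ii)$\Rightarrow$(i). Fix a solution $u$ with Schwartz initial data of norm one. It is bounded, say by $B$. Choose a cube $Q$ so large that $C\int_0^T\int_{Q^c}|u|^2\le\frac12$. Applying \eqref{e:ob} to $u(t,x-x_0)$ gives $\frac12\le CTB^2\int_{x_0+Q}a$ for every $x_0$, which is (i).
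\end{proof}

\subsection{Comb GCC}\label{s:comb}
We recall the definition from \cite[Section 4.4]{GK26}. For $\theta\in\mathbb S^{d-1}$, let $O_\theta$ be an orthogonal map taking $e_d$ to $\theta$. For $M>0$, set
\[
a_{\theta,M}(x')=\inf_{t\in\Rb}\frac1M\int_t^{t+M}a\big(O_\theta(x',y)\big)\,dy,\qquad x'\in\Rb^{d-1}.
\]
If $a$ is uniformly continuous then so is $a_{\theta,M}$, as an infimum of functions with a common modulus of continuity. A function on $\Rb^0$ is a number, and we call it relatively dense if it is positive.

\begin{definition}\label{d:comb}
Let $\rho>0$. When $d=0$, put $\Lambda(a;\rho)=1/a\in[1,\infty]$. When $d\ge1$, let $\Lambda(a;\rho)$ be the infimum of those $\lambda\ge1$ for which $\mathbb S^{d-1}$ can be covered by caps, with centers $\theta$ and radii $\ep_\theta$, so that for suitable lengths $M_\theta>0$
\[
\ep_\theta M_\theta+(\ep_\theta\lambda)^{-1}<\rho,\qquad\Lambda(a_{\theta,M_\theta};\rho)\le\lambda.
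\]
The \emph{comb GCC} is the condition that $\Lambda(a;\rho)<\infty$ for all $\rho>0$.
\end{definition}

A separate definition for $d=2$ is given in \cite[Section 4.1]{GK26}. There the bound on $\Lambda(a_{\theta,M_\theta};\rho)$ is replaced by the requirement that the functions $a_{\theta,M_\theta}$ be relatively dense with fixed constants. The next observation, also made in \cite{GK26}, covers both versions and uses only one direction of the covering.

\begin{lemma}\label{l:comb}
Let $a:\Rb^d\to[0,1]$ be uniformly continuous. If some $a_{\theta,M}$ is relatively dense, then so is $a$. Consequently the comb GCC implies relative density.
\end{lemma}
\begin{proof}
Let $a_{\theta,M}$ be relatively dense with constants $L,\gamma$. By Fubini's theorem, $a$ has integral at least $\gamma L^{d-1}M$ over every box $O_\theta(Q'\times[t,t+M])$, where $Q'\subset\Rb^{d-1}$ is an axis-parallel cube of side $L$. Every cube of side $\sqrt{(d-1)L^2+M^2}$ in $\Rb^d$ contains such a box. This proves the first claim, which already covers the planar definition.

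If $d\ge1$ and $\Lambda(a;1)<\infty$, then $\Lambda(a_{\theta,M};1)<\infty$ for some $\theta$ and $M$. If $d=0$ and $\Lambda(a;1)<\infty$, then $a>0$. Iterating the first claim therefore proves the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comb}]
By Lemma \ref{l:comb}, $a$ is relatively dense. So is $a^2$, by the Cauchy--Schwarz inequality, and $a^2$ is uniformly continuous. Apply Theorem \ref{thm:dense} to $a^2$.
\end{proof}

\section{Proof of Proposition \ref{p:main}}\label{s:proof}
\subsection{Preparatory Lemma}
Let $h$ be bounded and continuous on the closed lower half-plane and holomorphic in its interior. Jensen's inequality states that
\begin{equation}\label{e:jensen}
\log|h(-i)|\le\int_\Rb\log|h(s)|\,\frac{ds}{\pi(1+s^2)}.
\end{equation}
This is the sub-mean value property of $\log|h|$, transferred from the disc by a M\"obius map; see \cite[Chapter II]{Gar07}.

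\begin{lemma}\label{l:jensen}
Let $g\in L^1(\Rb^d)$, let $q_1,\dots,q_n:\Rb^d\to[0,\infty)$ be measurable, and set
\[
F(s)=\int_{\Rb^d}e^{-i\sum_js_jq_j(\eta)}g(\eta)\,d\eta,\qquad\operatorname{Im}s_j\le0.
\]
If $\Omega\subset\Rb^n$ is a Borel set with $\mu(\Omega)\ge\alpha$, then for every $\ep\in(0,1]$,
\begin{equation}\label{e:two}
|F(-i,\dots,-i)|^2\le\ep^{\alpha-1}\int_\Omega|F|^2\,d\mu+\ep^\alpha\int_{\Rb^n}|F|^2\,d\mu.
\end{equation}
\end{lemma}
\begin{proof}
Because $q_j\ge0$, the function $F$ is bounded and continuous, and it is holomorphic in each $s_j$ for $\operatorname{Im}s_j<0$. Apply \eqref{e:jensen} in one variable after another. Tonelli's theorem applies since $\log|F|$ is bounded above, and we obtain
\[
\log|F(-i,\dots,-i)|^2\le\int\log|F|^2\,d\mu.
\]
Let $w=1$ on $\Omega$ and $w=\ep$ elsewhere, so that $\int\log w\,d\mu\ge(1-\alpha)\log\ep$. Adding these two inequalities and using the concavity of the logarithm,
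\[
\log\big(\ep^{1-\alpha}|F(-i,\dots,-i)|^2\big)\le\int\log\big(w|F|^2\big)\,d\mu\le\log\int w|F|^2\,d\mu.
\]
Since $w\le\one_\Omega+\ep$, this gives \eqref{e:two}.
\end{proof}

\subsection{Averaging over phase space}
\begin{proof}[Proof of Proposition \ref{p:main}]
Write $u(t)=e^{-itp(D)}u_0$. Fix a nonnegative $\varphi\in C_c^\infty(B(0,r))$ with $\ltwo{\varphi}=1$. Since $\hat\varphi(0)>0$, the number $m=\int_{|\eta|\le1}|\hat\varphi|^2\,d\eta$ lies in $(0,1]$. The windowed Fourier transform of $u$ is
\begin{align}
W(t,x,\xi)&=(2\pi)^{-d/2}\int e^{-iy\cdot\xi}\varphi(x-y)u(t,y)\,dy\notag\\
&=(2\pi)^{-d/2}\int e^{ix\cdot\eta-itp(\xi+\eta)}\hat\varphi(\eta)\hat u_0(\xi+\eta)\,d\eta.\label{e:W}
\end{align}
Plancherel's theorem in $\xi$ gives $\int|W(t,x,\xi)|^2\,d\xi=\int\varphi(x-y)^2|u(t,y)|^2\,dy$. Therefore, for every $t\in\Rb$,
\begin{equation}\label{e:planch}
\int_{\Rb^d}\int_{\Rb^d}|W|^2\,d\xi\,dx=\ltwo{u_0}^2,\qquad\int_E\int_{\Rb^d}|W|^2\,d\xi\,dx\le\int_{E_r}|u(t,y)|^2\,dy.
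\end{equation}

For each $x,\xi\in\Rb^d$, define
\[
F_{x,\xi}(s)=(2\pi)^{-d/2}\int e^{-i\sum_js_jq_j(\xi,\eta)}e^{ix\cdot\eta}\hat\varphi(\eta)\hat u_0(\xi+\eta)\,d\eta.
\]
The product $\hat\varphi(\eta)\hat u_0(\xi+\eta)$ is integrable in $\eta$ by Cauchy--Schwarz. So, by (a) and (b), the inequality \eqref{e:two} holds with $F=F_{x,\xi}$ and $\Omega=\Omega_{x,\xi}$. We integrate it over $(x,\xi)$ and estimate each side.

On the left, Plancherel's theorem in $x$ and (a) give
\begin{align}
\iint|F_{x,\xi}(-i,\dots,-i)|^2\,dx\,d\xi
&=\iint e^{-2\sum_jq_j(\xi,\eta)}|\hat\varphi(\eta)|^2|\hat u_0(\xi+\eta)|^2\,d\eta\,d\xi\notag\\
&\ge\kappa\ltwo{u_0}^2,\qquad\text{where }\kappa=me^{-2K}.\label{e:left}
\end{align}

On the right, $s$ is real. Put $t(s)=T\sum_js_j$ and $z(s,\xi)=T\sum_js_jv_j(\xi)$. The terms $c_j(\xi)$ in \eqref{e:q} contribute only a factor of modulus one to $F_{x,\xi}(s)$, so comparison with \eqref{e:W} shows that
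\[
|F_{x,\xi}(s)|=\big|W\big(t(s),\,x+z(s,\xi),\,\xi\big)\big|.
\]
Moreover, $s\in\Omega_{x,\xi}$ exactly when $t(s)\in[0,T]$ and $x+z(s,\xi)\in E$. We integrate in $x$ first, with $s$ and $\xi$ fixed, and translate $x$ to remove the shift $z(s,\xi)$. The identity in \eqref{e:planch} then gives
\begin{equation}\label{e:right1}
\iint\int_{\Rb^n}|F_{x,\xi}|^2\,d\mu\,dx\,d\xi=\ltwo{u_0}^2,
\end{equation}
and the inequality in \eqref{e:planch} gives
\begin{align}
\iint\int_{\Omega_{x,\xi}}|F_{x,\xi}|^2\,d\mu\,dx\,d\xi
&\le\int_{\{0\le t(s)\le T\}}\norm{u(t(s))}_{L^2(E_r)}^2\,d\mu(s)\notag\\
&\le\frac1T\int_0^T\norm{u(t)}_{L^2(E_r)}^2\,dt.\label{e:right2}
\end{align}
In the last step we fixed $s_2,\dots,s_n$, bounded the density in $s_1$ by $1$, and changed variables from $s_1$ to $t=t(s)$.

Combining \eqref{e:two} with \eqref{e:left}, \eqref{e:right1} and \eqref{e:right2},
\[
\kappa\ltwo{u_0}^2\le\frac{\ep^{\alpha-1}}{T}\int_0^T\norm{u(t)}_{L^2(E_r)}^2\,dt+\ep^\alpha\ltwo{u_0}^2.
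\]
Choose $\ep=(\kappa/2)^{1/\alpha}$, which is less than $1$. Subtracting the last term and dividing by $\ep^\alpha=\kappa/2$ leaves
\[
\ltwo{u_0}^2\le\frac{1}{\ep T}\int_0^T\norm{u(t)}_{L^2(E_r)}^2\,dt.
\]
This is the stated estimate with $A=2/m$.
\end{proof}

\end{document}
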